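\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.2in]{geometry}

\title{Splicing and representations of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\PU}{\mathit{PU}}
\newcommand{\PSL}{\mathit{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}

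\begin{document}

\begin{abstract}
We prove that the fundamental group of a closed, oriented 3-manifold is either abelian or has an irreducible complex representation of dimension two or three. Neither dimension can be omitted. This extends Zentner's theorem on homology spheres to all closed, oriented 3-manifolds, and implies that lens space recognition lies in coNP, assuming the generalized Riemann hypothesis. The main step uses instanton Floer homology to construct irreducible $U(2)$- or $U(3)$-representations for unions of two knot complements whose gluing map need not identify meridians with longitudes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How large must a matrix group be in order to see that a 3-manifold group is non-abelian? Residual finiteness provides a non-abelian representation for each such group separately, but with no bound on its dimension. For homology spheres, gauge theory shows that $2\times2$ matrices suffice. Building on Kronheimer and Mrowka's work on Property P \cite{km-p}, Zentner \cite{zentner} proved that every homology sphere $Y\not\cong S^3$ admits an irreducible representation
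\[\pi_1(Y)\to\SL(2,\C).\]
The difficult case is that of a splice of two knot complements. Lidman, Pinz\'on-Caicedo, and Zentner \cite{lpcz} later found $\SU(2)$-representations for all toroidal homology spheres. Baldwin and Sivek \cite{bs} recovered both results from a bound on the framed instanton homology of a splice, and proposed extending Zentner's theorem to rational homology spheres with $|H_1(Y)|<5$. Ghosh, Sivek, and Zentner \cite{gsz} extended it to manifolds whose first homology is $2$-torsion or $3$-torsion.

In dimension two, some restriction on the homology cannot be avoided. Motegi \cite{motegi} glued the complements of two nontrivial torus knots so that the meridian of each is the Seifert fiber of the other. If a two-dimensional representation of the resulting group is non-abelian on one side, then the fiber of that side acts as a scalar. The whole of the other side then acts by scalars, hence so does the first meridian, which is absurd. It follows that these toroidal manifolds have only abelian representations in $\GL(2,\C)$.

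Our main theorem says that one more dimension is enough, with no restriction at all. Closed manifolds are connected throughout.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, oriented 3-manifold with non-abelian fundamental group. Then there is an irreducible representation
\[\pi_1(Y)\to\GL(d,\C)\quad\text{with } d=2\text{ or }d=3.\]
If $Y$ is a graph manifold, then this representation can be taken to be unitary.
\end{theorem}

Motegi's manifolds show that $d=3$ is needed, and the quaternionic space form $S^3/Q_8$ shows that $d=2$ is needed. The excluded manifolds are $S^3$, the lens spaces, $S^1\times S^2$, and $T^3$.

The heart of the proof is a gluing theorem for unitary representations. In its simplest form it reads as follows.

\begin{theorem}\label{thm:gluing}
Let $K_1$ and $K_2$ be knots in homology spheres, whose complements are irreducible and have incompressible boundary. Let $Y$ be obtained by gluing these complements by any homeomorphism for which $n=|H_1(Y;\Z)|$ is finite. Suppose that the Alexander polynomial of $K_2$ does not vanish at any $n$th root of unity, as is automatic when $n$ is a prime power. Then $\pi_1(Y)$ has an irreducible representation in $U(2)$ or $U(3)$.
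\end{theorem}

No higher-rank gauge theory is involved. Ordinary instanton homology supplies a long path of $\SU(2)$-representations on each side of the torus. When $n>1$, these paths can miss each other in the pillowcase. We instead place the two representations in \emph{overlapping} $2\times2$ blocks of a $3\times3$ matrix. The remaining diagonal entries absorb the discrepancy caused by $H_1(Y)$, and the matching condition becomes the intersection of two paths which cross a square in complementary directions.

Zentner used his theorem to show that 3-sphere recognition lies in coNP, assuming the generalized Riemann hypothesis. Theorem \ref{thm:main} gives the same conclusion for lens spaces, among which we count $S^3$ here.

\begin{corollary}\label{cor:lens}
Assume the generalized Riemann hypothesis. Then the problem of deciding whether a triangulated closed, oriented 3-manifold is a lens space lies in coNP.
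\end{corollary}

Lackenby and Schleimer \cite{ls} proved that this problem lies in NP. Hoffman and Petersen \cite{hp} proved unconditionally that it lies in coNP when the input is promised to be Seifert fibered.

Our proof of Theorem \ref{thm:main} uses non-unitary representations only when hyperbolic pieces are present. It therefore does not settle the question \cite[Problem 3.105(A)]{kirby} of whether every homology sphere other than $S^3$ has a nontrivial $\SU(2)$-representation. It does suggest a version of that question for arbitrary 3-manifolds.

\begin{conjecture}
Every closed, oriented 3-manifold with non-abelian fundamental group admits an irreducible representation in $U(2)$ or $U(3)$.
\end{conjecture}

We collect background in \S\ref{sec:background}, and prove the results above in \S\ref{sec:proof}. The proofs rely on Theorem \ref{thm:crossing} and Proposition \ref{prop:betti}, which are established in \S\ref{sec:pillowcase} and \S\ref{sec:betti}. Our use of holonomy perturbations follows \cite{zentner,lpcz}. The reduction to a counterexample which is minimal under degree-one maps, and the idea of gluing on a twisted $I$-bundle over the Klein bottle, are adapted from \cite{gsz}.

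\section{Background}\label{sec:background}

A \emph{character} is a homomorphism $\chi$ to $\C/\Z$, written additively, which we identify with the one-dimensional representation $e^{2\pi i\chi}$. It is unitary when it takes values in $\R/\Z$.

A \emph{knot manifold} is a compact, connected, oriented, irreducible 3-manifold $M$ with $b_1(M)=1$, whose boundary $T$ is an incompressible torus. Its \emph{longitude} $\lambda$ is the slope of finite order in $H_1(M)$, and we call this order $o$. The following facts are standard.
\begin{itemize}
\item The kernel of $H_1(T)\to H_1(M)$ is generated by $o\lambda$. Thus, a character of $\pi_1(T)$ extends over $M$ if and only if it kills $o\lambda$.
\item A generator of $H^1(M;\Z)$ maps $H_1(T)$ onto $o\Z$.
\item The group $H_1(M,T)$ is isomorphic to the torsion subgroup of $H_1(M)$.
\item Since $H_2(M)=0$, representations in $\PU(2)$ and $\PSL(2,\C)$ lift to $U(2)$ and $\GL(2,\C)$, respectively. The same is true for rational homology spheres.
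\end{itemize}

Let $\hat T=\Hom(\pi_1(T),\R/\Z)$. The quotient of this torus by $\chi\mapsto-\chi$ is the pillowcase. We define
\[\Gamma(M)=\{\chi\in\hat T\mid \chi\oplus(-\chi)\text{ extends to a representation }\pi_1(M)\to\SU(2)\}.\]
This set is compact, symmetric, and semi-algebraic in $\hat T\cong S^1\times S^1$. When $\lambda$ is nullhomologous, the abelian representations contribute exactly the circle $\chi(\lambda)=0$, so every representation with $\chi(\lambda)\neq0$ is irreducible.

We will use the following observation; compare \cite[Theorem 19]{klassen}.

\begin{lemma}\label{lem:alexander}
Suppose that $H_1(M)\cong\Z$, with generator $\mu$, and that $\chi\oplus(-\chi)$ is a limit of irreducible $\SU(2)$-representations of $\pi_1(M)$. Then the Alexander polynomial $\Delta_M$ vanishes at $e^{4\pi i\chi(\mu)}$.
\end{lemma}

\begin{proof}
The abelian representations form a copy of $\SU(2)$ in $\Hom(\pi_1(M),\SU(2))$. If $\Delta_M(e^{4\pi i\chi(\mu)})\neq0$, then the Zariski tangent space at $\chi\oplus(-\chi)$ is three-dimensional, so all nearby representations lie in this copy.
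\end{proof}

Now let $W$ be a closed, oriented 3-manifold, and let $w\subset W$ be an \emph{admissible} multicurve, meaning one with odd intersection number with some closed, oriented surface. The instanton homology $I_*(W)_w$, which we take over $\C$, is the Floer homology of a perturbed Chern--Simons functional, and does not depend on the perturbation. The unperturbed critical points are the conjugacy classes of representations $\pi_1(W- w)\to\SU(2)$ which send the meridians of $w$ to $-1$.

\begin{theorem}[Kronheimer--Mrowka]\label{thm:km}
If $W$ is irreducible, or is the connected sum of an irreducible manifold and a rational homology sphere, then $I_*(W)_w\neq0$ for every admissible $w$. If $W$ is irreducible and $w$ has odd intersection with a connected, Thurston norm minimizing surface of genus $g\geq2$, then $\dim I_*(W)_w\geq4$.
\end{theorem}

The irreducible case is \cite[Theorem 7.21]{km-excision}. Its proof shows that the operator $\mu(\Sigma)$ associated to a norm minimizing surface has eigenvalue $2g-2$, and by the $\Z/8$ grading it then has the four eigenvalues $i^r(2g-2)$. The extension to connected sums follows from \cite[Theorem 1.3, Corollary 1.4, \S7.7]{scaduto}. Indeed, for admissible $w$ the framed group $I^\#(W,w)$ vanishes if and only if $I_*(W)_w$ does, and $I^\#$ is multiplicative under connected sum and nonzero for rational homology spheres.

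Suppose next that $W=M\cup_TM'$ and $w\subset M'$. Define $\Gamma^w(M')\subset\hat T$ in the same way as $\Gamma(M')$, using representations of $\pi_1(M'-w)$ which send the meridians of $w$ to $-1$.

\begin{theorem}[Zentner]\label{thm:zentner}
Suppose that $w$ is admissible and $I_*(W)_w\neq0$. If $\Phi$ is the time-one map of an area-preserving isotopy of $\hat T$ which commutes with $\chi\mapsto-\chi$, then
\[\Gamma(M)\cap\Phi(\Gamma^w(M'))\neq\emptyset.\]
\end{theorem}

This is the argument of \cite[Theorem 7.2]{zentner}. By \cite[Theorems 3.3 and 4.2]{zentner}, there is a holonomy perturbation in a collar $T\times[0,1]$ for which the two boundary values of any perturbed flat connection are related by a map as $C^0$-close to $\Phi$ as we like. If the two compact sets above were disjoint, then the perturbed functional would have no critical points.

\section{The proofs}\label{sec:proof}

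We begin by stating the two results whose proofs are postponed.

\begin{theorem}\label{thm:crossing}
Let $M$ be a knot manifold with nullhomologous longitude $\lambda$, such that either $H_1(M)\cong\Z$ or $M(\lambda)$ contains no non-separating sphere. Let $\sigma\neq\lambda$ be a slope such that every representation $\rho:\pi_1(M)\to\SU(2)$ with $\rho(\sigma)=\pm1$ is abelian. Then there are paths $\chi_t\in\Gamma(M)$ and $(p_t,q_t)\in[0,1]^2$, for $0\leq t\leq1$, with
\[\chi_t(\lambda)\equiv p_t\quad\text{and}\quad 2\chi_t(\sigma)\equiv q_t\pmod \Z,\]
such that $p_0=0$ and $p_1=1$, and $0<p_t,q_t<1$ whenever $0<t<1$.
\end{theorem}

\begin{proposition}\label{prop:betti}
If $Y$ is closed, oriented, and irreducible, with $b_1(Y)>0$ and $\pi_1(Y)$ non-abelian, then $\pi_1(Y)$ has an irreducible representation in $U(2)$ or $U(3)$.
\end{proposition}

In the next three results, $Y=M_1\cup_TM_2$ is a rational homology sphere formed from two knot manifolds. Their longitudes $\lambda_1$ and $\lambda_2$ are then distinct slopes, whose orders we denote by $o_1$ and $o_2$.

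\begin{lemma}\label{lem:extend}
Let $\{i,j\}=\{1,2\}$, and let $\rho$ be an irreducible representation of $\pi_1(M_i)$ for which $\rho(\lambda_j)^{o_j}$ is a scalar. Then $\pi_1(Y)$ has an irreducible representation of the same dimension, which is unitary if $\rho$ is.
\end{lemma}

\begin{proof}
Since $\lambda_j$ has infinite order in $H_1(M_i)$, we can tensor $\rho$ with a character to arrange that $\rho(\lambda_j)^{o_j}=1$. The restriction of $\rho$ to $\pi_1(T)$ then factors through the image of $H_1(T)$ in $H_1(M_j)$. It takes values in a divisible abelian group, namely the units of the commutative algebra that it generates, or a maximal torus in the unitary case. It therefore extends to $H_1(M_j)$.
\end{proof}

The next lemma is the source of the three-dimensional representations.

\begin{lemma}\label{lem:block}
Suppose that $o_2=1$. Let $\rho_1$ and $\rho_2$ be two-dimensional representations of $\pi_1(M_1)$ and $\pi_1(M_2)$, whose restrictions to $\pi_1(T)$ are $\chi\oplus(-\chi)$ and $\psi\oplus(-\psi)$, respectively. Suppose that
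\begin{equation}\label{eq:match}
o_1\chi(\lambda_1)=2o_1\psi(\lambda_1)\quad\text{and}\quad 2\chi(\lambda_2)=\psi(\lambda_2)
\end{equation}
in $\C/\Z$. If $\rho_2$ is irreducible, then $\pi_1(Y)$ has an irreducible representation of dimension two or three, which is unitary if $\rho_1$ and $\rho_2$ are.
\end{lemma}

\begin{proof}
Since $\lambda_1$ and $\lambda_2$ are linearly independent, there is a character $\beta$ of $\pi_1(T)$ with
\[\beta(\lambda_1)=\chi(\lambda_1)\quad\text{and}\quad\beta(\lambda_2)=\psi(\lambda_2).\]
By \eqref{eq:match}, the characters $\beta-\chi$ and $\beta-2\psi$ kill $o_1\lambda_1$, and so extend over $M_1$. Likewise, $\beta-\psi$ and $\beta-2\chi$ kill $\lambda_2$, and so extend over $M_2$. Choose such extensions, and consider the representations
\[\big(\rho_1\otimes(\beta-\chi)\big)\oplus(\beta-2\psi)\quad\text{and}\quad(\beta-2\chi)\oplus\big(\rho_2\otimes(\beta-\psi)\big)\]
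of $\pi_1(M_1)$ and $\pi_1(M_2)$. Both restrict on $\pi_1(T)$ to
\[(\beta-2\chi)\oplus\beta\oplus(\beta-2\psi),\]
with $\rho_1$ occupying the first two coordinates and $\rho_2$ the last two. They thus define a three-dimensional representation of $\pi_1(Y)$. Since $\rho_2$ is irreducible, one of its composition factors has dimension at least two. If $\rho_1$ and $\rho_2$ are unitary, then all of the characters above can be chosen unitary.
\end{proof}

\begin{proposition}\label{prop:gluing}
Suppose that $o_1=o_2=1$, and let $n$ be the distance between $\lambda_1$ and $\lambda_2$. Assume that:
\begin{enumerate}
\item either $H_1(M_1)\cong\Z$, or $M_1(\lambda_1)$ contains no non-separating sphere; and
\item $H_1(M_2)\cong\Z$, and $\Delta_{M_2}$ does not vanish at any $n$th root of unity.
\end{enumerate}
Then $\pi_1(Y)$ has an irreducible representation in $U(2)$ or $U(3)$.
\end{proposition}

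\begin{proof}
We may assume that there is no irreducible representation in $U(2)$. By Lemma \ref{lem:extend}, Theorem \ref{thm:crossing} then applies to $M_1$ with $\sigma=\lambda_2$, and to $M_2$ with $\sigma=\lambda_1$. We obtain paths $\chi_s\in\Gamma(M_1)$ and $\psi_t\in\Gamma(M_2)$, with
\[(\chi_s(\lambda_1),2\chi_s(\lambda_2))\equiv(p_s,q_s)\quad\text{and}\quad(2\psi_t(\lambda_1),\psi_t(\lambda_2))\equiv(q'_t,p'_t).\]
The path $(p_s,q_s)$ joins the left side of the unit square to the right side, while $(q'_t,p'_t)$ joins the bottom to the top.

We claim that $0<q'_t<1$ even when $t\in\{0,1\}$. For $0<t<1$, the point $\psi_t$ comes from an irreducible representation. By compactness, each endpoint $\psi$ therefore comes from a limit $\rho$ of irreducible representations. If $2\psi(\lambda_1)=0$, then $\rho(\lambda_1)=\pm1$, so $\rho$ is abelian. Moreover, $2\psi$ kills both $\lambda_1$ and $\lambda_2$, so its order divides $n$. Lemma \ref{lem:alexander} then produces an $n$th root of unity at which $\Delta_{M_2}$ vanishes, contrary to our assumption.

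The two paths in the square must meet, say where $p_s=q'_t$ and $q_s=p'_t$. These equalities are precisely \eqref{eq:match} for $\chi_s$ and $\psi_t$. By the claim we have $0<p_s<1$, so that $0<s<1$, and hence $0<q_s=p'_t<1$. Thus $\psi_t(\lambda_2)\neq0$, which means that $\psi_t$ comes from an irreducible representation. We conclude by Lemma \ref{lem:block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
The distance between the longitudes is $|H_1(Y)|$, so this is a special case of Proposition \ref{prop:gluing}. Note that $\Delta_{K_2}$ has no root of prime power order, since $\Delta_{K_2}(1)=\pm1$.
\end{proof}

\begin{remark}
Let $Y$ be Motegi's manifold built from two right-handed trefoils. Then $\lambda_1=\mu_2-6\mu_1$ and $\lambda_2=\mu_1-6\mu_2$ in terms of the meridians, and $n=35$. The irreducible representations of $\pi_1(M_1)$ have $\chi(\mu_2)=\frac12$ and $\frac1{12}<\chi(\mu_1)<\frac5{12}$, and symmetrically for $M_2$. One checks that $\chi(\mu_1)=\psi(\mu_2)=\frac3{16}$ solves \eqref{eq:match}.
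\end{remark}

We need two elementary facts for the proof of the main theorem. First, a free product of two nontrivial abelian groups has an irreducible representation in $U(2)$: take a non-scalar diagonal representation of each factor, with respect to two generic orthonormal bases. Second, for any $p,q,r\geq2$ there are
\begin{equation}\label{eq:triangle}
\text{non-commuting }A,B\in\SU(2)\text{ such that }A^p,\ B^q,\text{ and }(AB)^r\text{ are scalars.}
\end{equation}
Indeed, the angles $\pi\lfloor k/2\rfloor/k$, for $k=p,q,r$, lie in $[\pi/3,\pi/2]$. They are therefore the side lengths of a nondegenerate spherical triangle, and so occur as the eigenvalue angles of such $A$, $B$, and $AB$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\|Y\|$ for the simplicial volume, which vanishes for graph manifolds. Call $Y$ a \emph{counterexample} if $\pi_1(Y)$ is non-abelian and has no irreducible representation of dimension two or three, where we count only unitary representations when $\|Y\|=0$. Suppose that a counterexample exists.

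Simplicial volumes of 3-manifolds form a well-ordered set \cite[Chapter 6]{thurston}, so we can choose a counterexample $Y$ with $\|Y\|$ minimal. Degree-one maps do not increase simplicial volume, and by a theorem of Rong \cite{rong} together with geometrization, every infinite sequence of degree-one maps between closed, oriented 3-manifolds eventually consists of homotopy equivalences. We may therefore assume that every degree-one map from $Y$ to a counterexample is a homotopy equivalence. Since degree-one maps are $\pi_1$-surjective, we deduce:
\begin{equation}\label{eq:minimal}
\text{if $Y\to Y'$ has degree one and is not $\pi_1$-injective, then $\pi_1(Y')$ is abelian.}
\end{equation}

If $Y$ were a nontrivial connected sum, then by \eqref{eq:minimal} its group would be a free product of nontrivial abelian groups, which is impossible. So $Y$ is irreducible, and it is a rational homology sphere by Proposition \ref{prop:betti}. It is not hyperbolic, since the holonomy representation would lift to an irreducible two-dimensional one. It is not Seifert fibered over $S^2$ with three singular fibers, since \eqref{eq:triangle} would give a projective representation of the base orbifold group, which lifts to an irreducible representation of $\pi_1(Y)$ in $U(2)$. By geometrization, $Y$ is toroidal.

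Write $Y=M_1\cup_TM_2$ as a union of knot manifolds. The group $\pi_1(Y)$ surjects onto
\[H_1(M_1,T)*H_1(M_2,T),\]
so one of these factors is trivial. Say it is the second, so that $H_1(M_2)\cong\Z$ and $o_2=1$. An incompressible, non-peripheral torus in $M_2$ bounds a smaller knot manifold $M_2'\subset M_2$, and $H_1(M_2',\partial M_2')$ vanishes because it is a quotient of $H_1(M_2,T)$. By Haken finiteness, we may thus choose $T$ so that $M_2$ is atoroidal. Then $M_2$ is either hyperbolic or Seifert fibered over a disk with two singular fibers.

A knot manifold with nullhomologous longitude admits a degree-one map to a solid torus, which is a homeomorphism on the boundary and takes the longitude to the meridian. Pinching $M_2$ in this way and applying \eqref{eq:minimal}, we find that
\begin{equation}\label{eq:cyclic}
\pi_1(M_1(\lambda_2))\text{ is finite cyclic.}
\end{equation}
We now consider four cases.

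\medskip\noindent\textbf{Case 1: $o_1=1$.} We will check the hypotheses of Proposition \ref{prop:gluing}. In this case we can pinch $M_1$ as well, so $\pi_1(M_2(\lambda_1))\cong\Z/n$. Each nontrivial character $\xi$ of this group is nontrivial on $T$, so
\[H^1(M_2;\C_\xi)\cong H^1(M_2(\lambda_1);\C_\xi)=0.\]
Hence $\Delta_{M_2}$ does not vanish at any $n$th root of unity.

It remains to rule out the possibility that $H_1(M_1)$ has torsion and
\[M_1(\lambda_1)\cong(S^1\times S^2)\#Z,\]
where $H_1(Z)$ is then this nontrivial torsion subgroup.

Suppose first that $n=1$. Then $M_1$ is the complement of a nullhomologous knot in the lens space $L=M_1(\lambda_2)$, and $|H_1(Z)|=|H_1(L)|$. Hom and Lidman \cite{hl} proved that if zero-surgery on a nullhomologous knot in a rational homology sphere $L$ yields $(S^1\times S^2)\#Z$, then either the knot bounds a disk or $\dim\hfhat(Z)<\dim\hfhat(L)$. The latter is impossible, since $\dim\hfhat(L)=|H_1(Z)|$, and the former contradicts the incompressibility of $T$.

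Suppose instead that $n\geq2$. We use the degree argument of Gerstenhaber and Rothaus \cite{gr}. Let $\mu$ be a slope at distance one from $\lambda_1$. Its image in
\[\pi_1(M_1(\lambda_1))=\langle t\rangle*\pi_1(Z)\]
has exponent sum $\pm1$ in $t$, and the image of $\lambda_2$ is $\mu^{\pm n}$. Fix a non-scalar diagonal representation of $\pi_1(Z)$ in $U(2)$. The map $U(2)\to U(2)$ which takes the value of $t$ to the resulting value of $\mu$ is homotopic to $t\mapsto t^{\pm1}$, and so is onto. We can therefore send $\mu$ to a non-diagonal matrix of order $n$. This gives a non-abelian representation of $\pi_1(M_1(\lambda_2))$, contradicting \eqref{eq:cyclic}.

Proposition \ref{prop:gluing} therefore applies, and $Y$ is not a counterexample.

\medskip\noindent\textbf{Case 2: $o_1\geq2$ and $M_2$ is Seifert fibered.} The quotient of $\pi_1(M_2)$ by the fiber is $\langle A,B\mid A^p,B^q\rangle$, and the peripheral subgroup maps onto $\langle AB\rangle$. Applying \eqref{eq:triangle} with $r=o_1$, and lifting from $\PU(2)$, we get an irreducible representation $\rho:\pi_1(M_2)\to U(2)$ with $\rho(\lambda_1)^{o_1}$ scalar. Lemma \ref{lem:extend} gives a contradiction.

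\medskip
In the remaining cases $M_2$ is hyperbolic, so $\|Y\|>0$ and we may use non-unitary representations.

\medskip\noindent\textbf{Case 3: $o_1\geq3$ and $M_2$ is hyperbolic.} Let $O$ be the orbifold whose underlying space is the rational homology sphere $M_2(\lambda_1)$, and whose singular set is the core of the filling, with order $o_1$. Every sphere meets this core an even number of times. A 2-suborbifold of non-negative Euler characteristic therefore meets $M_2$ in a sphere, an annulus, or a torus, and so $O$ is irreducible and atoroidal. By the orbifold theorem \cite{blp}, $O$ is geometric.

It is not Seifert fibered, since a singular circle of order at least three would be a fiber, and $M_2$ would be Seifert fibered. So $O$ is hyperbolic, Euclidean, or spherical. In the first case its holonomy in $\PSL(2,\C)$ is irreducible. In the other two, consider the linear part of the holonomy, or one of its two projections from $\SO(4)$ to $\SO(3)$. This has non-cyclic finite image in $\SO(3)=\PU(2)$, since otherwise $O$ would be Seifert fibered.

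In each case, lifting gives an irreducible representation $\rho:\pi_1(M_2)\to\GL(2,\C)$ with $\rho(\lambda_1)^{o_1}$ scalar. Lemma \ref{lem:extend} again gives a contradiction.

\medskip\noindent\textbf{Case 4: $o_1=2$ and $M_2$ is hyperbolic.} The mod 2 reduction $\epsilon$ of a generator of $H^1(M_1;\Z)$ vanishes on $T$. By duality, the restriction map
\[H^1(M_1;\Q_\epsilon)\to H^1(T;\Q)\]
has rank one, where $\Q_\epsilon$ is the associated sign representation. A cocycle with nonzero restriction gives a surjection of $\pi_1(M_1)$ onto the infinite dihedral group $D_\infty=\Z\rtimes\Z/2$, which restricts to a nonzero homomorphism $\eta:\pi_1(T)\to\Z$. By \eqref{eq:cyclic}, the quotient of $D_\infty$ by the translation $\eta(\lambda_2)$ is cyclic, so we may assume that $\eta(\lambda_2)=1$.

Let $\mu$ generate the kernel of $\eta$. Then $\mu$ and $\lambda_2$ form a basis of $H_1(T)$, and $M_2(\mu)$ is a homology sphere. If it is not $S^3$, then it has an irreducible $\SL(2,\C)$-representation \cite{zentner}, whose restriction to $T$ factors through $\eta$. Every element of $\SL(2,\C)$ is conjugated to its inverse by an involution in $\GL(2,\C)$, so this restriction extends to $D_\infty$, and hence over $M_1$. This is a contradiction. So $M_2$ is the complement of a hyperbolic knot in $S^3$, with meridian $\mu$. Write
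\[\lambda_1=m\mu+e\lambda_2,\qquad e=\eta(\lambda_1).\]

If $e=0$, then there is an irreducible $\SU(2)$-representation with $\rho(\lambda_1)^2=-1$ by \cite[Corollary 7.17]{km-excision}, and Lemma \ref{lem:extend} gives a contradiction. So $e\neq0$.

The manifold $M_2(\lambda_1)$ has no irreducible representation of dimension two or three, by Lemma \ref{lem:extend}. Since $\|M_2(\lambda_1)\|<\|M_2\|\leq\|Y\|$, it is not a counterexample, so it is a lens space. A lens space surgery on a hyperbolic knot in $S^3$ is integral \cite{cgls} and has order at least $14$ \cite{baker}. Thus $e=\pm1$ and $|m|\geq14$. Consider the class
\[\kappa=4\lambda_1-e\lambda_2=4m\mu+3e\lambda_2,\]
which is either primitive or three times a primitive class. The maximal cusp torus of $M_2$ has area at least $3.35$ \cite{cm}, so lengths on it satisfy
\[\ell(\kappa)\,\ell(\lambda_1)\geq3.35\,|\kappa\cdot\lambda_1|=3.35\,|m|>(2\pi)^2.\]
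The $2\pi$ theorem \cite{bh} says that filling along a class of length greater than $2\pi$ yields a negatively curved manifold, or by the same proof an orbifold if the class is not primitive. Hence $\ell(\lambda_1)\leq2\pi$, so $\ell(\kappa)>2\pi$. By geometrization, the filling of $M_2$ along $\kappa$ is hyperbolic.

The group of this filling has no 2-torsion, so its holonomy lifts to $\SL(2,\C)$ \cite{culler}. We obtain an irreducible representation $\rho_2$ of $\pi_1(M_2)$ with $\rho_2(\kappa)=1$. The peripheral subgroup preserves the core geodesic, so $\rho_2$ restricts on $T$ to $\psi\oplus(-\psi)$ for a character $\psi$ with $\psi(\kappa)=0$.

Choose $\theta\in\C/\Z$ with $2\theta=\psi(\lambda_2)$. Let $\rho_1$ be pulled back from the representation of $D_\infty$ induced from the character $k\mapsto k\theta$ of $\Z$. Then $\rho_1$ restricts on $T$ to $\chi\oplus(-\chi)$, where $\chi=\theta\eta$, and
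\[2\chi(\lambda_2)=\psi(\lambda_2),\qquad2\chi(\lambda_1)=e\psi(\lambda_2)=4\psi(\lambda_1).\]
This is \eqref{eq:match}, so Lemma \ref{lem:block} gives a final contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
We must certify that a given $Y$ is not a lens space. Homology can be computed in polynomial time, so we may assume that $H_1(Y)$ is finite cyclic. By geometrization, $\pi_1(Y)$ is then non-abelian, and Theorem \ref{thm:main} provides a homomorphism to $\GL(3,\C)$ with non-abelian image.

Kuperberg \cite[Theorem 3.4]{kuperberg} proved the following under the generalized Riemann hypothesis. Fix an affine algebraic group $G$ over $\Z$. If a finitely presented group has a homomorphism to $G(\C)$ with non-abelian image, then it has one to $G(\Z/p)$, for a prime $p$ with $\log p$ bounded by a polynomial in the length of the presentation. We take $G=\GL(3)$, together with the presentation given by the triangulation. The prime $p$ and the images of the generators are the required certificate.
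\end{proof}

\section{The pillowcase image of a knot manifold}\label{sec:pillowcase}

In this section we prove Theorem \ref{thm:crossing}. Let $M$, $\lambda$, and $\sigma$ be as in that theorem, and let $n$ be the distance between $\lambda$ and $\sigma$. Cutting $\hat T$ along the circle $\chi(\lambda)=0$ gives an annulus $[0,1]\times(\R/n\Z)$, with coordinates
\[x\equiv\chi(\lambda)\quad\text{and}\quad y\equiv\chi(\sigma)\pmod\Z.\]
We write $\Gamma$ for the preimage of $\Gamma(M)$ in this annulus. It contains both boundary circles. Our hypothesis on $\sigma$ says that $\Gamma$ is disjoint from the open segments
\begin{equation}\label{eq:segments}
\{0<x<1,\ y=k/2\},\qquad k\in\Z/2n\Z.
\end{equation}

We first dispose of non-separating spheres. The lemma below plays the role of the cabling argument in \cite{lpcz}, which it replaces by a computation of area.

\begin{lemma}\label{lem:sphere}
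Under the hypotheses of Theorem \ref{thm:crossing}, the manifold $M(\lambda)$ contains no non-separating sphere.
\end{lemma}

\begin{proof}
Suppose that it does. Then by hypothesis $H_1(M)\cong\Z$, and $M(\lambda)\cong(S^1\times S^2)\#Z$ for a homology sphere $Z$. In particular, $\Delta_M=1$.

The sphere meets the core of the filling an odd number of times, so some product of an odd number of conjugates of $\lambda^{\pm1}$ is trivial in $\pi_1(M)$. No representation can therefore send $\lambda$ to $-1$. By compactness, $\Gamma$ misses a neighborhood of the circle $x=\frac12$.

Next, we claim that every $\SU(2)$-representation with $\rho(\lambda)=1$ is abelian. Such a representation factors through $\langle t\rangle*\pi_1(Z)$. If it is not abelian, then it is nontrivial, and hence non-abelian, on the perfect group $\pi_1(Z)$. A slope $\mu$ dual to $\lambda$ has exponent sum $\pm1$ in $t$. As in Case 1 above, we can then change the value of $t$ so that $\rho(\mu)=1$. The result is a non-abelian representation with $\rho(\sigma)=1$, contrary to our hypothesis.

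By this claim, compactness, and Lemma \ref{lem:alexander}, there are no representations with $x$ small and positive. So for small $\delta>0$, the set $\Gamma$ misses the circles $x=\delta$ and $x=\frac12-\delta$.

Let $C$ be the closed curve which follows $x=\delta$ for $0\leq y\leq n/2$, follows $x=\frac12-\delta$ for $n/2\leq y\leq n$, and passes between these circles along two of the segments \eqref{eq:segments}. Then $C$ misses $\Gamma$, and divides the annulus $\{0<x<\frac12\}$ into two pieces of equal area. We round its corners while keeping both properties. There is then a compactly supported, area-preserving isotopy of this annulus which carries the circle $x=\frac14$ to $C$. Extending it symmetrically, we get a map $\Phi$ as in Theorem \ref{thm:zentner} such that
\begin{equation}\label{eq:miss}
\Gamma(M)\cap\Phi\big(\{\chi(\lambda)=\pm\tfrac14\}\big)=\emptyset.
\end{equation}

Now let $N$ be the twisted $I$-bundle over the Klein bottle, with
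\[\pi_1(N)=\langle a,b\mid bab^{-1}=a^{-1}\rangle\]
and peripheral subgroup $\langle a,b^2\rangle$. Glue $N$ to $M$ so that $a$ is identified with $\lambda$. The resulting manifold $W$ is irreducible. Let $w\subset N$ be a curve representing $b$. It meets the vertical annulus over $a$ once, and this annulus can be capped off by two Seifert surfaces in $M$, so $w$ is admissible. Thus $I_*(W)_w\neq0$ by Theorem \ref{thm:km}.

The curve $w$ is dual to the nonzero class in $H^2(N;\Z/2)$. A representation contributing to $\Gamma^w(N)$ therefore gives matrices $A,B\in\SU(2)$ with $BAB^{-1}=-A^{-1}$, where $\pm A$ is the holonomy around $a$. This forces $\operatorname{tr}A=0$, so
\[\Gamma^w(N)\subset\{\chi(\lambda)=\pm\tfrac14\}.\]
Now \eqref{eq:miss} contradicts Theorem \ref{thm:zentner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crossing}]
Let $w$ be the core of the filling solid torus $M'\subset M(\lambda)$. Since $b_1(M(\lambda))=1$, Lemma \ref{lem:sphere} and Theorem \ref{thm:km} imply that $I_*(M(\lambda))_w\neq0$. The set $\Gamma^w(M')$ is the circle $x=\frac12$.

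The segments \eqref{eq:segments} cut the annulus into closed rectangles
\[\Pi_k=[0,1]\times[k/2,(k+1)/2].\]
We claim that for some $k$, the two sides $x=0$ and $x=1$ lie in the same component of $\Gamma\cap\Pi_k$. If not, then each $\Pi_k$ contains a path from its bottom to its top which misses $\Gamma$. All of the segments \eqref{eq:segments} then lie in one component of the complement of $\Gamma$.

The involution $\chi\mapsto-\chi$ acts on the open annulus $\{0<x<1\}$ with two fixed points $P$ and $Q$, and the quotient is an open disk. Both $P$ and $Q$ lie on the segments \eqref{eq:segments}, so they can be joined by an embedded arc in this disk which misses the image of $\Gamma$. We can choose the arc so that its preimage $C$ is a smooth, invariant circle.

Any two arcs from $P$ to $Q$ in the disk are isotopic, and $C$ bisects the area of the annulus by symmetry. Moser's argument therefore shows that $C=\Phi(\{x=\frac12\})$ for some $\Phi$ as in Theorem \ref{thm:zentner}; see the proof of \cite[Theorem 7.2]{zentner}. Since $C$ misses $\Gamma$, this contradicts that theorem and proves the claim.

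The compact set $\Gamma\cap\Pi_k$ is triangulable, since $\Gamma(M)$ is semi-algebraic, so it contains a path $(x_t,y_t)$ from $x=0$ to $x=1$. Passing to a subpath, we may assume that $0<x_t<1$ for $0<t<1$. The interior of the path then also avoids the segments \eqref{eq:segments}. We take $p_t=x_t$ and $q_t=2y_t-k$.
\end{proof}

\section{Manifolds with positive first Betti number}\label{sec:betti}

Theorem \ref{thm:km} gives flat $\SO(3)$-connections on these manifolds. The only difficulty is that their holonomy might be the Klein four-group, which is abelian.

\begin{proof}[Proof of Proposition \ref{prop:betti}]
Suppose that $\pi_1(Y)$ has no irreducible representation in $U(2)$ or $U(3)$. Then every representation in $\SO(3)$ is abelian.

Let $H=H^1(Y;\Z/2)$, and let $V\subset H$ consist of the reductions of integral classes, so that $\dim V=b_1(Y)$. Independent classes $a,b\in H$ define a surjection
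\[\pi_1(Y)\to(\Z/2)^2\subset\SO(3)=\PU(2),\]
with $w_2=a^2+ab+b^2$. It lifts to $U(2)$ if and only if $w_2$ vanishes on $H_2(Y;\Z)$, that is, if and only if $w_2z=0$ for all $z\in V$. Any lift is irreducible. Since $a^2z=az^2=0$ for $z\in V$, and likewise for $b$, we conclude that no independent pair $a,b$ satisfies $abz=0$ for all $z\in V$.

For each nonzero $a\in V$, the cup product therefore gives an injection
\[H/\langle a\rangle\to(V/\langle a\rangle)^*.\]
It follows that $H=V$, and that the alternating form $\omega_a(b,z)=abz$ has kernel exactly $\langle a\rangle$. In particular, $b_1(Y)=2m+1$ is odd.

We claim that $m\leq1$. Using the integral triple product, view $\omega_a$ as a skew-symmetric matrix whose entries are linear in the coordinates of $a$. Its signed maximal Pfaffians form a vector $v(a)$ of polynomials of degree $m$. This vector lies in the kernel of $\omega_a$, and over any field it is nonzero exactly when that kernel is one-dimensional. Since $a$ also lies in the kernel, for $m\geq1$ we have $v(a)=f(a)\,a$ with $f$ an integral form of degree $m-1$. If $m\geq2$, then $f$ has a nontrivial zero mod 2 by the Chevalley--Warning theorem, which is a contradiction.

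For admissible $w$, the critical points of the Chern--Simons functional give $\SO(3)$-representations with $w_2$ dual to $w$. Such a representation does not reduce to $\SO(2)$, since $w_2$ is not the reduction of a torsion class. Its image is thus the Klein four-group. If $m=0$ this is impossible, as $\dim H=1$, so there are no critical points. This contradicts Theorem \ref{thm:km}.

It remains to treat the case $m=1$, in which the triple product on $H\cong(\Z/2)^3$ is nonzero. Suppose that the Thurston norm of $Y$ vanishes. Then there are three incompressible tori with nonzero triple intersection number. They cannot all be vertical in Seifert pieces of the JSJ decomposition, so $Y$ is a flat manifold with $b_1(Y)=3$. This makes $Y$ the 3-torus, contrary to our assumption on $\pi_1(Y)$.

There is therefore a connected, norm minimizing surface of genus at least two. Choosing $w$ to meet it once, we have
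\[\dim I_*(Y)_w\geq4\]
by Theorem \ref{thm:km}.

On the other hand, the cup product $\Lambda^2H\to H^2(Y;\Z/2)$ is an isomorphism, so there is a single plane $\langle a,b\rangle\subset H$ with $ab$ dual to $w$. The group $H$ acts transitively on the critical points with stabilizer $\langle a,b\rangle$, so there are two of them. Their deformation spaces are sums of groups $H^1(Y;\R_c)$, where $\R_c$ is the sign representation of a nonzero $c\in\langle a,b\rangle$. These groups vanish, since otherwise $\pi_1(Y)$ would surject onto $D_\infty$, which has irreducible representations in $U(2)$. Both critical points are thus nondegenerate, and $\dim I_*(Y)_w\leq2$, a contradiction.
\end{proof}

\end{document}
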